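\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sph}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\yy}{\mathsf{y}}
\DeclareMathOperator{\area}{Area}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Minimal surfaces of fixed topology in $\Sph^4$]{Minimal surfaces of fixed topology and unbounded area embedded in the round $4$-sphere}
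\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed orientable surface of positive genus, and every closed nonorientable surface of even genus at least four, has infinitely many noncongruent minimal embeddings in $\Sph^4$. Their areas tend to infinity, so the area bound and the compactness theorem for embedded minimal surfaces in $\Sph^3$ fail in codimension two in every positive genus. For these surfaces, this answers a question raised by Karpukhin, Kusner, McGrath and Stern.

The proof attaches a prescribed number of small handles to long circle-invariant tori which spiral around the Clifford torus. The handles are modeled on Hoffman--Osserman catenoids in $\R^4$, and the lengths of the tori are selected by Diophantine approximation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Lawson showed in 1970 that $\Sph^3$ contains closed embedded minimal surfaces of every genus \cite{Law}. Later work has shown that such surfaces are scarce once the genus $g$ is fixed. For $g=0$ and $g=1$ the only examples are the equator \cite{Alm} and the Clifford torus \cite{Bre}. For any $g$, the estimate $\lambda_1\geq 1$ of Choi--Wang \cite{CW} and the Yang--Yau inequality \cite{YY} bound the area by $8\pi(g+1)$, and Choi--Schoen \cite{CS} proved that the space of these surfaces is smoothly compact.

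Much less is known in $\Sph^4$, the first sphere in which nonorientable surfaces embed. Karpukhin, Kusner, McGrath and Stern \cite{KKMS} recently constructed minimal embeddings of all closed nonorientable surfaces in $\Sph^4$, with area below $8\pi$. They obtain finitely many examples of each genus, and their number grows exponentially with the genus. They also raise the possibility \cite[Remark 1.3]{KKMS} that a single topological type has infinitely many minimal embeddings in $\Sph^4$, contrary to what is expected in $\Sph^3$. We show that this is so.

\begin{theorem}\label{Tmain}
Let $M$ be a closed surface which is either orientable of genus at least one, or nonorientable of even genus at least four. Then there is a sequence of minimal embeddings of $M$ in the round sphere $\Sph^4$ whose areas tend to infinity. In particular, $M$ has infinitely many pairwise noncongruent minimal embeddings.
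\end{theorem}

For orientable surfaces the theorem is sharp. An embedded two-sphere in $\Sph^4$ has trivial normal bundle, so if it is minimal then it is an equator by a theorem of Ruh \cite{Ruh}.

Infinite families of \emph{immersed} examples are classical. They include the circle-invariant tori of Hsiang--Lawson \cite{HL}, Uhlenbeck \cite{Uhl} and Ferus--Pedit \cite{FP}, and Bryant's superminimal surfaces of every conformal type \cite{Bry}; see also \cite{CanFam}. Surfaces in a four-manifold generally intersect, and the difficulty is to avoid all double points while the area grows. Embedded examples come from Plateau problems \cite{Law}, eigenvalue optimization \cite{KKMS}, and gluing, as in the doubling of the Clifford torus by Kapouleas--Yang \cite{KY} and Caniato's recent version of it in $\Sph^4$ \cite{CanNeg}. Those sequences have genus tending to infinity. To our knowledge, no surface of negative Euler characteristic was known to have infinitely many minimal embeddings in $\Sph^4$.

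The torus case of Theorem \ref{Tmain} arises along the way (Lemma \ref{Lsep}). The remaining cases follow from a more precise statement.

\begin{theorem}\label{Tprecise}
Let $m\geq1$, let $M$ be either of the two closed surfaces with $\chi(M)=-2m$, and let $\mathcal U$ be a neighborhood of the Clifford torus in $\Sph^4$. There is a constant $C$ and, for infinitely many integers $n$, an embedded minimal surface $\Sigma_n\subset\mathcal U$ diffeomorphic to $M$ such that the following hold.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $C^{-1}n\leq\area(\Sigma_n)\leq Cn$.
\item $\Sigma_n$ is invariant under a dihedral group of order $2m$.
\item $\Sigma_n$ contains $m$ annuli, each of which converges after dilation by $n\log n$ to an embedded Hoffman--Osserman catenoid in $\R^4$.
\end{enumerate}
\end{theorem}

Since $\lambda_1\cdot\area$ is bounded in terms of the topology \cite{YY,Kar}, we also obtain the following.

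\begin{corollary}
For each $M$ as in Theorem \ref{Tmain}, the space of minimal embeddings of $M$ in $\Sph^4$ is noncompact, and the infimum of $\lambda_1$ over this space is zero.
\end{corollary}

\begin{remark}
We prove nothing about the Klein bottle or about surfaces of odd Euler characteristic. Our surfaces are invariant under an orientation-reversing isometry of $\Sph^4$. Their normal Euler number is therefore zero, and Whitney's congruence \cite{Mas} forces $\chi$ to be even.
\end{remark}

\subsection{Handles on spiralling tori}
A circle-invariant minimal surface projects to a curve in a three-dimensional orbit space. We use closed curves which lie over a fixed planar Lissajous curve, traverse it $n$ times, and turn in the remaining angular direction. As for Lissajous knots \cite{BHJS}, a suitable choice of phases keeps the strands apart at every crossing. This gives embedded tori $X_n$ whose sheets are at distance at least $c/n$ from one another.

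We arrange that two sheets which nearly cross are separated by a bounded distance \emph{along} the torus, and join them by $m$ necks. As in doubling constructions \cite{KY,Kap}, a neck which bridges a gap of size $1/n$ has size only
\[
\tau=\frac1{n\log n}.
\]
The main estimate says that, away from the necks, the torus moves by only $O(\tau)$. This is less than the distance between sheets, so the surface stays embedded. The estimate must hold along a torus of length comparable to $n$, on which the Jacobi operator has many small eigenvalues. We control the invariant part of the perturbation by exact conservation laws. We control the oscillatory part by computing all oscillatory Jacobi fields from the associated family and choosing $n$ to avoid resonance. As in Traizet's method of opening nodes \cite{Tra}, the conformal structure is among the unknowns. We construct a harmonic map and adjust this structure until the Hopf differential vanishes.

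\subsection{Outline of the paper}
Section \ref{Sinv} reviews circle-invariant surfaces, and Section \ref{Sjac} computes their Jacobi fields. In Section \ref{Stori} we select the tori $X_n$ and prove the linear estimate. Section \ref{Sneck} describes the necks. The minimal surfaces are constructed in Section \ref{Sexist} and shown to be embedded in Section \ref{Semb}. Appendix \ref{Sapp} contains some expansions at the Clifford torus.

\section{Circle-invariant minimal surfaces}\label{Sinv}

\subsection{Coordinates}
View $\Sph^4$ as the unit sphere in $\C^2\times\R$, with points $(z_1,z_2,x)$. On $\{z_1z_2\neq0\}$ we use the coordinates
\[
\theta=\arg z_1,\qquad \phi=\arg z_2-2\arg z_1,\qquad y=|z_1|^2-|z_2|^2,\qquad x,
\]
with coordinate vectors $e_\theta,e_\phi,e_y,e_x$. Maps into this set are regarded as $\R^4$-valued, with $\theta,\phi$ defined modulo $2\pi$. The metric $\la\cdot,\cdot\ra$ depends only on $(y,x)$. Translation along $e_\theta$ is the circle action $e^{tA}(z_1,z_2,x)=(e^{it}z_1,e^{2it}z_2,x)$. The linear map
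\[
\iota(\theta,\phi,y,x)=(-\theta,-\phi,y,-x)
\]
is the isometry $(z_1,z_2,x)\mapsto(\bar z_1,\bar z_2,-x)$.

Let $w=s+it\in\C$. The harmonic map equation reads $\Delta X=\Ncal(X)$, where $\Ncal(X)$ is quadratic in $\nabla X$ with coefficients depending on $(y,x)$. The Hopf differential $\Hcal=\la X_w,X_w\ra$ of a harmonic map is holomorphic, and a harmonic immersion with $\Hcal=0$ is minimal.

For an \emph{invariant} map $X=\gamma(s)+te_\theta$ the equation becomes the ODE
\begin{equation}\label{Eode}
\gamma''=\Ncal(\gamma+te_\theta).
\end{equation}
It has the first integrals $E=|\gamma'|^2-|e_\theta|^2$ and $J_i=|z_i|^2(\arg z_i)'$. We put $\hh=4\Hcal=E-2i(J_1+2J_2)$. The Clifford torus is the solution $X_C=(t-2s,5s,0,0)$.

\subsection{Separation of variables}
Equation \eqref{Eode} is a Neumann system \cite{Uhl,FP}, which separates in spheroconal coordinates \cite{Mos}. Near the Clifford torus, replace $(y,x)$ by coordinates $(u,v)$ near $(\frac52,0)$ defined by
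\[
|z_1|^2=\tfrac13(u-1)(1-v^2),\qquad |z_2|^2=\tfrac1{12}(4-u)(4-v^2),\qquad x=\tfrac12\sqrt u\,v .
\]
With $B(c)=(c-1)(4-c)$, one has $|e_\theta|^2=5-u-v^2$ and
\[
(d|z_1|)^2+(d|z_2|)^2+dx^2=(u-v^2)\Big(\frac{du^2}{4uB(u)}-\frac{dv^2}{B(v^2)}\Big).
\]
Define a new time $\sigma$ by $ds=(u-v^2)\,d\sigma$, and write a dot for $d/d\sigma$. After multiplication by $u-v^2$ the energy equation separates. Thus there is a fourth integral $J_0$ such that
\begin{gather}
\dot u^2=4uP(u),\qquad \dot v^2=P(v^2),\label{Esep}\\
P(c)=B(c)^2+(Ec-J_0)B(c)-3J_1^2(4-c)-12J_2^2(c-1).\notag
\end{gather}
The angles satisfy
\begin{equation}\label{Eang}
\begin{aligned}
\frac{d\arg z_1}{d\sigma}&=3J_1\Big(\frac1{u-1}-\frac1{v^2-1}\Big),\\
\frac{d\arg z_2}{d\sigma}&=12J_2\Big(\frac1{4-u}-\frac1{4-v^2}\Big).
\end{aligned}
\end{equation}
Parametrize $J_0$ and $J_2>0$ by $\eps=(\eps_1,\eps_2)$, where
\[
J_0=-\tfrac74-\eps_1+\eps_2,\qquad 36J_2^2=(\tfrac94-\eps_1)(4-\eps_2),
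\]
and write $I=(\eps,\hh)$ for the four real integrals. When $\hh=0$,
\[
P=(B-\tfrac94+\eps_1)(B+4-\eps_2),\qquad \dot\phi=36J_2\Big(\frac1{B(u)}-\frac1{B(v^2)}\Big).
\]
The Clifford torus has $I=0$. From now on $\eps_1,\eps_2$ are positive and small. Every smallness condition on $\eps$ will be independent of the integers $a,b,n$ chosen later.

For $\hh$ near $0$, the variables $u$ and $v$ oscillate between simple turning points, with $\sigma$-periods $T_1$ and $T_2$. Write $u=u(\alpha)$ and $v=v(\beta)$, where $\dot\alpha=2\pi/T_1$ and $\dot\beta=2\pi/T_2$. We normalize so that $u$ is even and decreasing on $[0,\pi]$, while $v$ is odd, increasing on $[-\frac\pi2,\frac\pi2]$, and satisfies $v(\pi-\beta)=v(\beta)$. By \eqref{Eang},
\[
\phi=\mathrm{const}+\Omega\sigma+G_1(\alpha)+G_2(\beta),
\]
where $G_1$ and $G_2$ are odd, with periods $2\pi$ and $\pi$. A similar formula holds for $\theta$.

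\begin{lemma}\label{Lcoord}
Near each level set with $\hh=0$, the phase space of \eqref{Eode} has coordinates $(I,\Theta)$, $\Theta\in\R^4$, with the following properties.
\begin{enumerate}[label=\emph{(\roman*)}]
\item For fixed $I$, the difference $\Theta-(\alpha,\beta,\phi,\theta)$ is an odd, $2\pi$-periodic function of $(\alpha,\beta)$.
\item The flow is $I'=0$, $\Theta'=\omega(I)$, where $(\omega_1,\omega_2,\omega_3)$ is a positive multiple of $(2\pi/T_1,2\pi/T_2,\Omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Subtracting the periodic parts of $\phi$ and $\theta$ from $(\alpha,\beta,\phi,\theta)$ gives coordinates $\Theta_0$ with $\dot\Theta_0=\omega_0(I)$. Write $u-v^2=\ell+\dot G_0$, with $\ell=\ell(I)>0$ and $G_0(\alpha,\beta)$ odd and periodic. Set $\Theta=\Theta_0+G_0\,\omega_0/\ell$. This is an increasing reparametrization of each flow line, hence a change of coordinates, and $\Theta'=\omega_0/\ell$.
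\end{proof}

Now let $\hh=0$, and put $\Phi_i=\Omega T_i$ and $\rho=T_2/T_1$. For $c\in\{1,4,c_+,c_-\}$, where $c_\pm=\frac52\pm\sqrt6$, let $\Omega_c$ be the $\sigma$-mean of
\begin{equation}\label{Erate}
\sqrt{-cP(c)}\;\Big|\frac1{u-c}-\frac1{v^2-c}\Big| .
\end{equation}
By \eqref{Eang}, the mean rates of $\arg z_1$ and $\arg z_2$ are $-\Omega_1$ and $\Omega_4$. So $\Omega=2\Omega_1+\Omega_4$. The next lemma is proved in Appendix \ref{Sapp}.

\begin{lemma}\label{Lexp}
The map $\eps\mapsto(\Phi_1,\Phi_2)$ extends to a diffeomorphism near $0$. Let $\partial$ be the derivative along the level curves of $\rho$, normalized by $\partial\eps_1=1$. As $\eps\to0$ we have $\rho\to\sqrt2$ and, uniformly in $\alpha,\beta$,
\begin{align*}
\partial\Phi_1&\to-\frac{\pi\sqrt{10}}{100},& \partial G_1(\alpha)&\to\frac{8\sqrt{10}}{225}\sin2\alpha,\\
\partial\Phi_2&\to-\frac{2\pi\sqrt5}{100},& \partial G_2(\beta)&\to-\frac{9\sqrt5}{400}\sin2\beta .
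\end{align*}
Moreover $\partial(\Omega_cT_1)/\partial\Phi_1$ tends to a limit $D(c)$, with
\[
D(1)=\frac{13}{15},\qquad D(4)=-\frac{11}{15},\qquad D(c_+)+D(c_-)=\frac{49\sqrt6}{15}.
\]
\end{lemma}

\subsection{Resonant solutions}
Fix coprime positive integers $a,b$. On the curve $\{\hh=0,\ \rho=a/b\}$ the motion of $(u,v)$ is periodic, with $\sigma$-period $aT_1=bT_2$. Let $T$ be the corresponding period in $s$, and set
\[
\Lambda_c=aT_1\Omega_c,\qquad 2\pi r=a\Phi_1=b\Phi_2=2\Lambda_1+\Lambda_4 .
\]
By Lemma \ref{Lexp}, $r$ is a parameter on this curve. Let $X_r=\gamma_r(s)+te_\theta$ be the solution with $\Theta(0)=0$. It is a conformal minimal immersion, and
\begin{equation}\label{Esym}
X_r(-w)=\iota X_r(w),\qquad X_r(w+T)=X_r(w)-\Lambda_1e_\theta+2\pi r\,e_\phi .
\end{equation}

\subsection{A conservation law}
The following identity, a form of Pohlmeyer's conservation law \cite{Poh}, extends the integrals $J_0$ and $J_2$ to maps which are not invariant.

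\begin{lemma}\label{Lcons}
Let $X$ be a harmonic map to $\Sph^4$, viewed as $\R^5$-valued. Put $\Qcal=X_{ww}\cdot X_{ww}$ and $\ell=|X_w|^2$. Then
\[
\Qcal_{\bar w}=2\ell_w\Hcal-\ell\Hcal_w .
\]
For an invariant solution as above with $\hh=0$, one has $4\Qcal=J_0+12iJ_2$.
\end{lemma}
\begin{proof}
The identity follows from $X_{w\bar w}=-\ell X$, $X\cdot X_{ww}=-\Hcal$ and $2X_w\cdot X_{ww}=\Hcal_w$. If $X$ is invariant and $\hh=0$, then $\Qcal$ is holomorphic and independent of $t$, hence constant. Also $2X_{ww}=-|AX|^2X-A^2X-iAX_s$, so
\[
4\Qcal=|A^2X|^2-|AX|^4-|AX_s|^2+2i(J_1+8J_2).
\]
Here $J_1=-2J_2$. At $\alpha=\beta=0$ we have $|A^2X|^2-|AX|^4=B(u)=\frac94-\eps_1$ and $|AX_s|^2=36J_2^2/B(u)=4-\eps_2$. The formula follows.
\end{proof}

\section{Jacobi fields}\label{Sjac}

Let $L_r$ be the linearization of $\Delta-\Ncal$ at $X_r$. It is the Jacobi operator of the energy, written in the coordinate frame. It is self-adjoint and preserves the Fourier modes $e^{ijt}$.

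At the Clifford torus, write $\xi_1,\xi_2,y,x$ for the variations of $\arg z_1$, $\arg z_2$, $y$, $x$, and put $A_1=(-2,1)$, $A_2=(1,2)$. The linearization $L_C$ is
\[
\big(\Delta\xi_1+A_1\!\cdot\!\nabla y,\ \ \Delta\xi_2-A_2\!\cdot\!\nabla y,\ \ \Delta y-2A_1\!\cdot\!\nabla\xi_1+2A_2\!\cdot\!\nabla\xi_2,\ \ \Delta x+5x\big).
\]
On $e^{i(\ell s+jt)}$ its symbol has determinant
\begin{equation}\label{Esymbol}
(\ell^2+j^2)^2(\ell^2+j^2-10)(\ell^2+j^2-5).
\end{equation}
For $j=1,2,3$ there are $4$, $4$ and $2$ real roots $\ell$, all simple, and the other roots have $|\mathrm{Im}\,\ell|\geq1$. For $j\geq4$ all roots have $|\mathrm{Im}\,\ell|\geq 2$. In this section we continue the ten oscillatory solutions from $X_C$ to $X_r$. We begin with Hermite's classical method for Hill's equation.

\begin{lemma}\label{Lhill}
Let $\mathsf V=|dX_r|^2=2(5-u-v^2)$ and $c\in\{1,4,c_\pm\}$. The equation $f''+(\mathsf V-c)f=0$ has two independent solutions with $f(s+T)=e^{\pm i\Lambda_c}f(s)$. As $\eps\to0$, they converge to $e^{\pm is\sqrt{5-c}}$ after normalization.
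\end{lemma}
\begin{proof}
Let $\Pi=(u-c)(v^2-c)$, and regard $c$ as a variable. The expression $\Pi'''+4(\mathsf V-c)\Pi'+2\mathsf V'\Pi$ is a polynomial in $c$ of degree at most one. It vanishes at $c=0,1,4$. Indeed, $\Pi$ is then a multiple of $x^2$, $|z_1|^2$ or $|z_2|^2$, and $x,z_1,z_2$ solve the corresponding Hill equations. So the expression vanishes identically, which means that
\[
2\Pi\Pi''-\Pi'^2+4(\mathsf V-c)\Pi^2
\]
is independent of $s$. At $c=u(s)$ it equals $-\dot u^2=-4uP(u)$. Being a polynomial in $c$, it equals $-4cP(c)$. Hence $|\Pi|^{1/2}\exp(\pm i\int\sqrt{-cP(c)}\,|\Pi|^{-1}ds)$ are solutions. Their phases have the $\sigma$-derivative $\pm$\eqref{Erate}.
\end{proof}

\begin{proposition}\label{Pjac}
For each pair $(j,\mathsf p)$ in Table \ref{Tab}, there is a solution $e^{ijt}\xi(s)$ of $L_r=0$ with $\xi(s+T)=e^{i\mathsf p}\xi(s)$. These ten solutions are linearly independent and depend continuously on $r$. The four in the second column are restrictions of complexified Killing fields of $\Sph^4$.
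\end{proposition}

\begin{table}[ht]
\caption{Phases of the oscillatory Jacobi fields. The last column refers to the non-Killing fields and gives the limit of $\frac1{2\pi}\frac{d}{dr}(\mathsf p+j\Lambda_1)$ as $\eps\to0$, by Lemma \ref{Lexp}.}\label{Tab}
\begin{tabular}{|c|c|c|c|}
\hline
$j$ & Killing $\mathsf p$ & non-Killing $\mathsf p$ & limit\\ \hline
$1$ & $-\Lambda_1$ & $\Lambda_1$ & $26/15$\\
$1$ & $\Lambda_1+\Lambda_4$ & $-\Lambda_1-\Lambda_4$ & $11/15$\\
$2$ & $\Lambda_4$ & $-\Lambda_4$ & $37/15$\\
$2$ & & $\pm(\Lambda_{c_+}+\Lambda_{c_-})$ & $(26\pm49\sqrt6)/15$\\
$3$ & $\Lambda_4-\Lambda_1$ & $\Lambda_1-\Lambda_4$ & $21/5$\\ \hline
\end{tabular}
\end{table}

\begin{proof}
The Killing fields are the root vectors of $\mathfrak{so}(5)$ with characters $z_1$, $\bar z_1z_2$, $z_2$ and $z_1z_2$. Their phases follow from \eqref{Esym}. The other fields will be Killing fields of associated surfaces.

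View $X=X_r$ as $\R^5$-valued, and let $\mathsf N(\mathsf u)=dX(\mathsf u)\wedge X\in\mathfrak{so}(5)$, so that $\mathsf N(\mathsf u)X=dX(\mathsf u)$. Since $X$ is harmonic, the connection $d-\mathsf N+\mathsf N(e^{i\vartheta}\cdot)$ on $\C\times\R^5$ is flat for each real $\vartheta$ \cite{Poh}. A parallel section $\mathsf a=\mathsf a^0X+\mathsf a^\top$, with $\mathsf a^\top\perp X$, satisfies
\[
d\mathsf a^0(\mathsf u)=\la\mathsf a^\top,dX(e^{i\vartheta}\mathsf u)\ra,\qquad \nabla_{\mathsf u}\mathsf a^\top=-\mathsf a^0\,dX(e^{i\vartheta}\mathsf u).
\]
Differentiating again gives $\Delta\mathsf a^0=-\mathsf V\mathsf a^0$. For two parallel sections it also shows that $\xi=\mathsf a^0\mathsf b^\top-\mathsf b^0\mathsf a^\top$ solves the Jacobi equation
\[
\nabla_s^2\xi+\nabla_t^2\xi+\mathsf V\xi-\la\xi,X_s\ra X_s-\la\xi,X_t\ra X_t=0 .
\]

Translation in $t$, composed with $e^{-tA}$, acts on the parallel sections. Its generator is $-(A-\mathsf N(\partial_t)+\mathsf N(e^{i\vartheta}\partial_t))$, evaluated at $w=0$. The matrix $A-\mathsf N(\partial_t)$ annihilates $X$, so it is orthogonal to the values of $\mathsf N$. By conformality, the norm of the generator is therefore independent of $\vartheta$. Its eigenvalues are thus $0,\pm i\mu_1,\pm i\mu_2$, with
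\[
\mu_1^2+\mu_2^2=5 .
\]
The associated family of $X_C$ consists of its compositions with rotations of $\C$. So for $X_C$ the pair $(\mu_1,\mu_2)$ traverses this circle with nonzero speed, and suitable eigenvectors $\mathsf a_1,\mathsf a_2$ have $\mathsf a_1^0=e^{i(-\mu_2s+\mu_1t)}$ and $\mathsf a_2^0=e^{i(\mu_1s+\mu_2t)}$. Let $\mathsf a_0$ span the kernel.

Let $\ell$ be a real root of \eqref{Esymbol}. If $\ell^2+j^2=5$, take $(\mu_1,\mu_2)=(j,-\ell)$ and the pair $\mathsf a_1,\mathsf a_0$. If $\ell^2+j^2=10$, take $\mu_1+\mu_2=j$, $\mu_1-\mu_2=\ell$ and the pair $\mathsf a_1,\mathsf a_2$. The resulting Jacobi field on $X_C$ is a nonzero multiple of $e^{i(\ell s+jt)}$. In all cases $\{\mu_1^2,\mu_2^2\}$ is $\{1,4\}$ or $\{c_+,c_-\}$, so the eigenvalues are simple.

For small $\eps$, the implicit function theorem gives a nearby $\vartheta$ for which $X_r$ has exactly the same $(\mu_1,\mu_2)$. Translation by $T$, composed with the inverse of the rotation in \eqref{Esym}, acts on the parallel sections and commutes with the generator. It therefore preserves each eigenline, and it fixes $\mathsf a_0$ since its determinant is one. For $l=1,2$ we have $\mathsf a_l^0=e^{i\mu_lt}f_l(s)$, where $f_l$ is a Floquet solution of the equation in Lemma \ref{Lhill} with $c=\mu_l^2$. Its Cauchy data at $0$ are close to those for $X_C$. So the multipliers of $\mathsf a_1$ and $\mathsf a_2$ have phases $-\mathrm{sgn}(\mu_2)\Lambda_{\mu_1^2}$ and $\mathrm{sgn}(\mu_1)\Lambda_{\mu_2^2}$. Adding phases gives Table \ref{Tab}. The ten fields are independent because their Cauchy data converge, as $\eps\to0$, to those of distinct plane waves.
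\end{proof}

\section{The tori $X_n$}\label{Stori}

\subsection{Crossings}
Let $a$ be odd, and put $\eta=2\pi\sigma/(aT_1)$. Along $\gamma_r$,
\[
\alpha=a\eta,\qquad\beta=b\eta,\qquad\phi=r\eta+G_1(a\eta)+G_2(b\eta).
\]
Let $\Lcal_r(\eta)$ be the $(y,x)$-component of $\gamma_r$. It is a closed plane curve of period $2\pi$. A \emph{crossing} is a pair of real numbers $\eta,\eta'$, distinct modulo $2\pi$, with $\Lcal_r(\eta)=\Lcal_r(\eta')$. Its \emph{offset} is $d(r)=(\phi(\eta')-\phi(\eta))/2\pi$.

\begin{lemma}\label{Lcross}
The curve $\Lcal_r$ is immersed, its self-intersections are transverse double points, and the set of crossings is independent of $r$. Every offset satisfies $d'(r)\notin\Z$.
\end{lemma}
\begin{proof}
Congruences are modulo $2\pi$. A crossing has $\alpha'\equiv\pm\alpha$, and $\beta'\equiv\beta$ or $\beta'\equiv\pi-\beta$. Since $a$ is odd, no pair $\eta,\eta'$ satisfies both $\alpha'\equiv-\alpha$ and $\beta'\equiv\pi-\beta$. Taking $\eta'=\eta$ shows that $\Lcal_r$ is immersed. It also follows that there are no triple points, and that $\dot u\dot v\neq0$ at a crossing. There remain two types of crossing. In each, exactly one of $\dot u,\dot v$ changes sign, so the branches are transverse.

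In the first type, $\alpha'-\alpha=2\pi j$ with $j\neq0$, and $\beta'\equiv\pi-\beta$. Then $2\beta\equiv\pi-2\pi j/\rho$ and $2\pi d=j\Phi_1-2G_2(\beta)$. By Lemma \ref{Lexp},
\[
2\pi\,\partial d=-\frac{\sqrt5}{200}\big(2\sqrt2\,\pi j-9\sin(2\pi j/\rho)+o(|j|)\big)
\]
as $\eps\to0$, uniformly in $j$. This is nonzero for $|j|\geq2$. It is also nonzero for $|j|=1$, because $\sin(\sqrt2\,\pi)<0$.

In the second type, $\beta'-\beta=2\pi j$ with $j\neq0$, and $\alpha'\equiv-\alpha$. Then $2\alpha\equiv-2\pi j\rho$ and $2\pi d=j\Phi_2-2G_1(\alpha)$, so
\[
2\pi\,\partial d=-\frac{\sqrt5}{450}\big(9\pi j-32\sqrt2\sin(2\pi j\rho)+o(|j|)\big).
\]
This is nonzero for $|j|\geq2$ because $18\pi>32\sqrt2$. It is nonzero for $|j|=1$ because $0<\sin(2\sqrt2\,\pi)<(3-2\sqrt2)\pi<0.54$.

Thus $d'\neq0$ for every crossing. Replacing $\eta'$ by $\eta'-2\pi l$ replaces $d$ by $d-lr$, so $d'\neq l$ for all $l\in\Z$.
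\end{proof}

\begin{lemma}\label{Lbase}
There are $a,b$ and a parameter $r_*$, with $\eps$ arbitrarily small, and a crossing $(-\eta_*,\eta_*)$ with $\eta_*>0$ and $x=0$, whose offset $d_0$ satisfies
\[
l_*:=d_0(r_*)\in\Z,\qquad 0<|d_0'(r_*)|<\tfrac12 .
\]
\end{lemma}
\begin{proof}
Choose intervals $I_1,I_2$ such that $\{\rho\in I_1,\ \Phi_2\in I_2\}$ consists of small positive $\eps$. There $|G_1|\leq1$ and $|\partial G_1|\leq|\partial\Phi_2|$. Take an integer $j$ with $j|I_2|>2\pi+4$. Then take $a/b\in I_1$ with $a$ odd and $b>2j+4$ a power of two. For $\eta_*=\pi j/b$, the pair $(-\eta_*,\eta_*)$ is a crossing with $x=0$, and $2\pi d_0=j\Phi_2+2G_1(a\eta_*)$. This varies by more than $2\pi$ as $\Phi_2$ ranges over $I_2$, so $d_0$ takes an integer value. Finally $|d_0'|\leq(j+2)/b$, and $d_0'\neq0$ by Lemma \ref{Lcross}.
\end{proof}

We fix these data. Let $s_*$ be the value of $s$ corresponding to $\eta_*$ when $r=r_*$. Constants denoted by $c$ and $C$ may depend on these choices and on $m$, but not on $n$.

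\subsection{Closing up}
Let $\mathcal D$ be the following finite set of functions of $r$. It contains the offset of one crossing over each double point of $\Lcal_r$, and the six functions $(\mathsf p+j\Lambda_1)/2\pi$ of the non-Killing Jacobi fields. By Lemma \ref{Lcross} and Table \ref{Tab}, $d'(r_*)\notin\Z$ for all $d\in\mathcal D$.

\begin{lemma}\label{Ldioph}
There are coprime pairs $(n,k)$ with $n\to\infty$, $k-nr_*\to1$, and
\begin{equation}\label{Enonres}
\dist\big(n\,d(k/n),\Z\big)\geq c>0\qquad\text{for all }d\in\mathcal D .
\end{equation}
\end{lemma}
\begin{proof}
By Dirichlet's theorem there are $p>0$ and arbitrarily large integers $N$ such that $Nr_*$ and all $Nd(r_*)$ lie within $N^{-p}$ of integers. Let $N'$ be the integer nearest to $Nr_*$, and suppose $N$ has $\omega$ distinct prime factors. Each of these primes divides $qN'+1$ for at most one residue class of $q$. By inclusion--exclusion, at least $2^{-\omega}Q-2^\omega$ integers $1\le q\leq Q$ have $qN'+1$ coprime to $N$. So there is such a $q$ with $q\leq4^\omega+1=N^{o(1)}$.

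Put $n=qN$ and $k=qN'+1$. These are coprime, $k-nr_*\to1$, and $\dist(nd(r_*),\Z)\to0$. Hence $n\,d(k/n)\equiv d'(r_*)+o(1)$ modulo $\Z$.
\end{proof}

From now on $n$ runs through this sequence and $r=k/n$. We write $X_n,\gamma_n,L_n,\eps_n$ for the corresponding objects. By \eqref{Esym}, $X_n$ descends to a minimal immersion of the torus
\[
\T_n=\C/(2\pi i\Z+\varpi_n\Z),\qquad \varpi_n=n(T+i\Lambda_1).
\]
Its area is comparable to $n$. Let $c_n(s)$ be the $(\phi,y,x)$-component of $\gamma_n(s)$, with $\phi$ taken modulo $2\pi$.

\begin{lemma}\label{Lsep}
If $\dist(c_n(s),c_n(s'))=o(1/n)$ along a sequence, then $s-s'\to0$ modulo $nT$. In particular, $X_n$ is an embedding for large $n$.
\end{lemma}
\begin{proof}
By Lemma \ref{Lcross}, the corresponding pair $(\eta,\eta')$ is within $o(1/n)$ of a crossing or of a pair $(\eta,\eta+2\pi l)$. In the first case, the difference of the $\phi$-coordinates is $\pm2\pi d(r)+2\pi lr+o(1/n)$ for some $d\in\mathcal D$ and $l\in\Z$. This contradicts \eqref{Enonres}. In the second case the difference is $2\pi lk/n+o(1/n)$, so $n$ divides $l$.

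If $X_n(w)=X_n(w')$, we deduce that $s'-s\to0$, and then from the $\theta$-coordinate that $w'-w\to0$. The $X_n$ are immersions with uniform $C^2$ bounds, so $w=w'$.
\end{proof}

\subsection{The linear estimate}
A bar will denote the mean in $t$. Let $\Kcal$ be the eight-dimensional space of Killing fields spanned by the real and imaginary parts of the four root vectors in Proposition \ref{Pjac}. Their restrictions $K(X_n)$ have mean zero. Fix a nonzero even cutoff function $\psi_1(s)\geq0$ supported in $|s|<s_*/2$. A nonzero Killing field cannot vanish on an open piece of $X_{r_*}$, since such a piece spans at least a hyperplane of $\R^5$. So $\int\psi_1|K(X_n)|^2\geq c|K|^2$.

Cut $\T_n$ into $O(n)$ bands of width between $1$ and $2$ in $s$. Let $\|h\|_*$ be the sum of the $L^{3/2}$ norms of $h$ on these bands.

\begin{proposition}\label{Plin}
Suppose $\xi$ and $h$ are $\R^4$-valued functions on $\T_n$ with $\bar\xi=\bar h=0$, and $K\in\Kcal$. Assume that
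\[
L_n\xi=h+\psi_1K(X_n),\qquad \int\psi_1\la\xi,K'(X_n)\ra=0\quad\text{for all }K'\in\Kcal .
\]
Then $\sup|\xi|+|K|\leq C\|h\|_*$.
\end{proposition}
\begin{proof}
Pairing the equation with the Jacobi field $K(X_n)$ gives $|K|\leq C\|h\|_*$. We may therefore absorb $\psi_1K(X_n)$ into $h$.

On the modes $|j|\geq4$, the symbol of $L_C$ is invertible for $|\mathrm{Im}\,\ell|\leq1$, by \eqref{Esymbol}. So $L_C$ has a Green's function on these modes which decays exponentially in $s$. With interior estimates, this bounds the supremum over bands of the $W^{2,3/2}$ norm of $\xi$ by the supremum over bands of the $L^{3/2}$ norm of $L_C\xi$. The operator $L_n-L_C$ has first order and coefficients of size $O(|\eps|^{1/2})$, so the same holds for $L_n$. Since $W^{2,3/2}\subset C^0$, this part of $\xi$ is bounded as claimed.

For $j=1,2,3$, the equation is a $T$-periodic first-order system in $\C^8$, uniformly close to the constant system of $L_C$. Exponential dichotomies persist under uniformly small perturbations \cite{Cop}. Applying this with the weights $e^{\pm s/2}$ shows that the system has $4$, $4$ and $2$ Floquet exponents, respectively, with real part in $[-\frac12,\frac12]$. The corresponding subspace is therefore spanned by the solutions $\xi_l$ of Proposition \ref{Pjac}, and its invariant complement is hyperbolic. This splitting converges as $r\to r_*$.

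The hyperbolic component of a bounded solution is $O(\|h\|_*)$. The remaining component is $\sum a_l(s)\xi_l(s)$, and by variation of constants each $a_l$ varies by $O(\|h\|_*)$ over an interval of length $nT$. Periodicity under $\varpi_n$ means that
\[
a_l(s+nT)\,e^{in(\mathsf p_l+j\Lambda_1)}=a_l(s).
\]
By \eqref{Enonres}, $a_l=O(\|h\|_*)$ for the non-Killing fields. Hence $\xi=K'(X_n)+O(\|h\|_*)$ for some $K'\in\Kcal$. The orthogonality condition gives $|K'|\leq C\|h\|_*$.
\end{proof}

\section{Models for the handles}\label{Sneck}

\subsection{Hoffman--Osserman catenoids}
By Lemma \ref{Lbase}, $\gamma_{r_*}(s_*)$ has $\phi=\pi l_*$ and $x=0$. So its orbit contains a fixed point of $\iota$ in $\Sph^4$. In this subsection we use the metric at that point, extended complex bilinearly. Put
\begin{gather*}
\mathsf v=\gamma_{r_*}'(s_*),\qquad \mathsf A(s+it)=s\mathsf v+te_\theta,\qquad V=\tfrac12(\mathsf v-ie_\theta),\\
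\pi^\pm=\tfrac12(1\pm\iota),\qquad d_*=\pi d_0'(r_*).
\end{gather*}
Thus $0<|d_*|<\pi/2$. The crossing is transverse, so the $y$- and $x$-components of $\mathsf v$ are both nonzero. Hence $\pi^\pm\mathsf v\neq0$, and $\mathsf v,\iota\mathsf v,e_\theta$ are linearly independent. These three vectors span the kernel of
\[
\nu=d\phi-\frac{d\phi(\mathsf v)}{dx(\mathsf v)}\,dx,
\]
and $\nu\circ\iota=-\nu$.

We treat the two topological types together, by setting
\begin{align*}
\jmath_\lambda(z)&=\lambda/z,&\lambda&\in\C\setminus0,&V^\sharp&=\iota V&&\text{if $M$ is orientable},\\
\jmath_\lambda(z)&=\lambda/\bar z,&\lambda&\in\R\setminus0,&V^\sharp&=\iota\bar V&&\text{if $M$ is nonorientable}.
\end{align*}
For $\zeta\in\C$, let $\mathsf F(\zeta)=d_*e_\phi+\pi^-\mathsf A\zeta$. Define a harmonic map $\C\setminus0\to\R^4$ by
\[
Z_{\zeta,\lambda}(z)=\mathsf Az+\iota\mathsf A\jmath_\lambda(z)+\mathsf F(\zeta)\log\big(|z|/|\lambda|^{1/2}\big).
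\]
Then $z\,\partial_zZ_{\zeta,\lambda}=Vz+\frac12\mathsf F-\lambda V^\sharp/z$. In the square of this vector, the coefficients of $z$ and $1$ are
\[
\mathbf q_\infty(\zeta,\lambda)=\Big(\la V,\mathsf F(\zeta)\ra,\ \tfrac14|\mathsf F(\zeta)|^2-2\lambda\la V,V^\sharp\ra\Big).
\]

\begin{lemma}\label{Lmodel}
The map $\mathbf q_\infty$ has a unique zero $(\zeta_*,\lambda_*)$, which is nondegenerate. The corresponding map $Z_*$ is an embedding.
\end{lemma}
\begin{proof}
The map $\pi^-\mathsf A$ is injective, and $\pi^-$ is an orthogonal projection. So $\zeta\mapsto\la V,\mathsf F(\zeta)\ra$ is an affine bijection of $\C$. At its zero $\zeta_*$, the vector $\mathsf F$ is orthogonal to $\mathsf v,\iota\mathsf v,e_\theta$, and $\nu(\mathsf F)=d_*\neq0$. Using $|\mathsf v|=|e_\theta|$ and $\mathsf v\perp e_\theta$, we find
\[
\la V,\iota V\ra=\tfrac12|\pi^+\mathsf v|^2>0,\qquad\la V,\iota\bar V\ra=-\tfrac12|\pi^-\mathsf v|^2<0 .
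\]
So $\lambda_*$ is unique. It is positive in the orientable case and negative in the other, and the zero is nondegenerate.

The function $\nu(Z_*)=d_*\log(|z|/|\lambda_*|^{1/2})$ determines $|z|$ and has nonzero radial derivative. On a circle $|z|=\mathrm{const}$, put $z=s+it$ and $c=|\lambda_*|/|z|^2$. There $Z_*$ is a constant plus $s(\mathsf v\pm c\,\iota\mathsf v)+t(1+c)e_\theta$, with the sign of $\lambda_*$. So each circle is mapped onto an ellipse by an injective affine map, and $Z_*$ is an embedding.
\end{proof}

The map $Z_*$ is conformal. It is one of the minimal annuli of total curvature $-4\pi$ found by Hoffman and Osserman \cite{HO}. Fix a closed ball $\mathcal B$ centered at $(\zeta_*,\lambda_*)$ on which $\lambda\neq0$.

\subsection{Inserting a neck}
Put $\tau=1/(n\log n)$ and $R=\frac1{10}\min(s_*,1/m)$. Let $s_n$ be the value of $s$ corresponding to $\eta_*$ on $\gamma_n$, and let $w_n=s_n-i\theta(\gamma_n(s_n))$. Then $X_n(w_n)$ has
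\begin{equation}\label{Egap}
\theta=x=0,\qquad \phi=\pi d_0(k/n)=\pi l_*+\frac{d_*+o(1)}n .
\end{equation}
Since $r-r_*=O(1/n)$, we also have
\begin{equation}\label{Enu}
\nu(\gamma_n'(s))=O\big(|s-s_n|+1/n\big).
\end{equation}

Let $C_0$ be a constant, let $(\zeta,\lambda)\in\mathcal B$, and let $Y$ be a $C^1$ map with
\begin{equation}\label{Eclose}
|Y-X_n|\leq C_0\tau,\qquad|\nabla Y-\nabla X_n|\leq\tau^{1/2}.
\end{equation}
In what follows, $n$ is large depending on $C_0$, and constants $C$ are independent of $C_0$. Put
\begin{gather*}
w_0=w_n+\zeta/n,\qquad \jmath=\jmath_{\lambda\tau^2},\qquad \varrho=\tau|\lambda|^{1/2},\\
\hat Y(z)=Y(w_0+z)-\pi l_*e_\phi,\qquad F=\frac{\pi^-\hat Y(0)}{\log(1/\varrho)} .
\end{gather*}
The involution $\jmath$ preserves the circle $|z|=\varrho$ and exchanges its two sides. Let $\psi$ be a cutoff function equal to $1$ for $|z|\leq R$ and supported in $|z|<2R$. For $\varrho^2/R\leq|z|\leq2R$, define
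\begin{equation}\label{Eneck}
\hat X=\hat Y+\psi\,\mathsf S,\qquad \mathsf S(z)=F\log|z|+\iota\big(\hat Y(\jmath z)-\hat Y(0)\big).
\end{equation}
Define also a source term, supported in $|z|\leq2R$, by
\[
f=\begin{cases}-\Ncal(\hat Y),&|z|<\varrho,\\
\Ncal(\hat X)-\Ncal(\hat Y)-2\nabla\psi\cdot\nabla\mathsf S-\mathsf S\,\Delta\psi,&|z|\geq\varrho.\end{cases}
\]
Finally, expand $z^2\la\hat X_z,\hat X_z\ra=\sum q_lz^l$ as a Fourier series on $|z|=\varrho$, and set $\mathbf q=(q_1/\tau,q_0/\tau^2)$.

\begin{lemma}\label{Lneck}
The following hold, uniformly in $Y$ and $(\zeta,\lambda)$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item $\hat X(\jmath z)=\iota\hat X(z)$ for $\varrho^2/R\leq|z|\leq R$. In the nonorientable case, $q_0$ is real.
\item $F=\tau(\mathsf F(\zeta)+o(1))$. The map $\tau^{-1}(\hat X(\tau z)-\pi^+\hat Y(0))-Z_{\zeta,\lambda}(z)$ tends to zero in $C^1_{\mathrm{loc}}(\C\setminus0)$. Hence $\mathbf q=\mathbf q_\infty+o(1)$.
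\item For $|z|\geq\varrho$, we have $|\mathsf S-F\log|z||\leq C\tau$ and $|\nabla\mathsf S|\leq C\tau/|z|$. Moreover $\|f\|_{L^{3/2}}\leq C\tau$ and $\|f\|_{L^3}\leq C\tau^{2/3}$.
\item If $\hat Y\in W^{2,3}$ and $\Delta\hat Y=\Ncal(\hat Y)+f$, then $\hat X$ is a smooth harmonic map.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\iota F=-F$, we have $\hat X(\jmath z)-\iota\hat X(z)=2F\log\varrho+2\pi^-\hat Y(0)=0$. In the nonorientable case, it follows that $z^2\la\hat X_z,\hat X_z\ra$ takes conjugate values at $z$ and $\jmath z$. This proves (i).

By \eqref{Egap} and \eqref{Eclose}, $n\,\pi^-\hat Y(0)=\mathsf F(\zeta)+o(1)$. Also $\log(1/\varrho)=(1+o(1))\log n$, and $d\hat Y=\mathsf A+o(1)$ for $|z|=O(\tau)$. Together with $\hat Y(0)=\pi^+\hat Y(0)-F\log\varrho$, this gives (ii).

The bounds on $\mathsf S$ follow from $|F|+\varrho\leq C\tau$. In particular $\nabla\hat X$ is bounded for $|z|\ge\varrho$. So $|f|\leq C\tau/(|z|+\tau)$, which gives (iii).

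In (iv), $\Delta\hat Y=0$ for $|z|<\varrho$. Hence $\Delta\mathsf S=0$ for $|z|>\varrho$, and there the definition of $f$ gives $\Delta\hat X=\Ncal(\hat X)$. By (i), the same equation holds for $|z|<\varrho$. Since $\hat X\in W^{2,3}_{\mathrm{loc}}$, it is a smooth solution.
\end{proof}

\section{Existence of the minimal surfaces}\label{Sexist}

\subsection{The equations}
Let $\Gamma$ be the dihedral group of order $2m$ generated by $w\mapsto w+2\pi i/m$ and $w\mapsto-w$. It acts on $\Sph^4$ through $e^{2\pi A/m}$ and $\iota$, and $X_n$ is equivariant. Let $\Kcal^\Gamma\subset\Kcal$ be the subspace of invariant fields. We look for $Y=X_n+\yy$, where $\yy\in C^1(\T_n;\R^4)$ satisfies
\[
\yy(w+2\pi i/m)=\yy(w),\qquad\yy(-w)=\iota\yy(w).
\]
The source $f$ is extended by these symmetries to the $2m$ disjoint discs of radius $2R$ centered at $\pm w_0+2\pi il/m$.

The conformal structure must also vary. Put $S_n=nT/2$. Let $\psi_2$ be a smooth odd function which vanishes for $|s|\leq S_n-1$, satisfies $\psi_2(s+2S_n)=\psi_2(s)+2$, and has derivatives bounded independently of $n$. For small $\delta\in\C$, the map $w\mapsto w+\delta\psi_2(s)$ identifies $\T_n$ equivariantly with
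\[
\T_{n,\delta}=\C/\big(2\pi i\Z+(\varpi_n+2\delta)\Z\big).
\]
It takes the circle $s=S_n$ to the circle $s=S:=S_n+\mathrm{Re}\,\delta$. Let $\Delta_\delta$ and $\Ncal_\delta$ be the operators pulled back from $\T_{n,\delta}$.

For $\kappa\in[0,1]$, consider the following system for $(\yy,\delta,K,\zeta,\lambda)$, with $K\in\Kcal^\Gamma$:
\begin{enumerate}[label=(\alph*)]
\item $\Delta_\delta Y-\Ncal_\delta(Y)=\kappa f+\psi_1K(X_n)$;
\item $\int\psi_1\la\yy,K'(X_n)\ra=0$ for all $K'\in\Kcal^\Gamma$;
\item the Hopf differential of $Y$ on $\T_{n,\delta}$ has mean zero on $s=S$;
\item $\kappa\,\mathbf q+(1-\kappa)\,\mathbf q_\infty=0$.
\end{enumerate}
By averaging over $\Gamma$, (b) holds for all $K'\in\Kcal$. Let $\mathcal O$ be the closed set
\[
\sup|\yy|+|\delta|+|K|\leq C_0\tau,\qquad\sup|\nabla\yy|\leq\tau^{1/2},\qquad(\zeta,\lambda)\in\mathcal B .
\]

\begin{proposition}\label{Papriori}
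There is a constant $C$, independent of $C_0$, such that for large $n$ every solution of \emph{(a)--(c)} in $\mathcal O$ satisfies
\[
\sup|\yy|+|\delta|+|K|\leq C\kappa\tau,\qquad\sup|\nabla\yy|=o(\tau^{1/2}).
\]
\end{proposition}
\begin{proof}
Let $\mm=\sup|\yy|+|\delta|+|K|+\kappa\tau$ and $\mathsf e=\kappa\tau+n\mm^2$. We will show that $\mm\leq C\mathsf e$. Since $n\mm\leq(C_0+1)/\log n\to0$, this implies $\mm\leq C\kappa\tau$.

By (a), $|\Delta_\delta\yy-\kappa f|\leq C(\mm+|\nabla\yy|)$. Interior estimates and Lemma \ref{Lneck}(iii) give, on every band,
\[
\|\yy\|_{W^{2,3/2}}\leq C\mm,\qquad\|\yy\|_{W^{2,3}}\leq C(\mm+\tau^{2/3}).
\]
The second bound gives the gradient estimate. The first gives $\|\nabla\yy\|_{L^3}\leq C\mm$. On the set $s_*+1\le s\le 2S_n-s_*-1$, which avoids the sources, we also have $\|\yy\|_{C^3}\leq C\mm$.

\emph{Step 1: the nonzero modes.} Let $\xi=\yy-\bar\yy$. Terms of (a) which are linear in $\bar\yy$ or in $\delta$ are independent of $t$. Hence
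\[
L_n\xi=\kappa(f-\bar f)+\psi_1K(X_n)+h,
\]
where $h$ has $L^{3/2}$ norm $O(\mm^2)$ on each band. Proposition \ref{Plin} gives $\sup|\xi|+|K|\leq C\mathsf e$.

\emph{Step 2: the integrals.} On $\T_{n,\delta}$, write $\bar Y=\gamma(s)+te_\theta$. The curve $\gamma$ is within $C\mm$ of $\gamma_n$ in $C^1$. Terms linear in $\xi$ have mean zero, so
\[
\gamma''=\Ncal(\gamma+te_\theta)+\kappa\bar f+\bar h_1,
\]
where $\bar h_1$ has integral norm $O(\mm^2)$ on unit intervals. In the coordinates of Lemma \ref{Lcoord}, this reads
\begin{equation}\label{Eforced}
|I'|+|\Theta'-\omega(I)|\leq C\big(\kappa|\bar f|+|\bar h_1|\big).
\end{equation}
Integrating this directly would lose a factor of $n$ in $I$, so we use the conservation laws instead.

On the strip $s_*+1<s<2S-s_*-1$, the map $Y$ is harmonic. So $\Hcal$ is holomorphic and $O(\mm)$ there, and $\bar\Hcal=0$ by (c). Expanding in Fourier series gives $|\Hcal|+|\Hcal_w|\leq C\mm e^{-s}$ for $s_*+2\leq s\leq S$. The function $\ell$ of Lemma \ref{Lcons} is within $C\mm$ of a function of $s$ in $C^1$. That lemma therefore gives
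\[
\Big|\frac d{ds}\bar\Qcal\Big|\leq C\mm^2e^{-s}\qquad\text{for }s_*+2\leq s\leq S .
\]
On the same interval, $\hh=4\bar\Hcal+O(\mm^2)=O(\mm^2)$, again because terms linear in $\xi$ have mean zero. For the same reason, and because $\gamma$ solves \eqref{Eode} there up to $O(\mm^2)$, Lemma \ref{Lcons} gives $4\bar\Qcal=J_0+12iJ_2+O(\mm^2)$. The pair $(J_0,J_2)$ determines $\eps$ smoothly. Writing $\eps$ for its value at $s=S$, we conclude that
\[
I(s)=(\eps,0)+O(\mm^2)\qquad\text{for }s_*+2\leq s\leq S .
\]
On $[0,s_*+2]$, \eqref{Eforced} gives $I(s)=(\eps,0)+O(\kappa\tau+\mm^2)$.

\emph{Step 3: the angles.} The symmetries of $Y$ force $x=y'=0$ at $s=0$ and at $s=S$. They also force $\theta(0)=\phi(0)=0$, $\phi(S)=\pi k$ and $\theta(S)=-\frac n2\Lambda_1-\mathrm{Im}\,\delta$. So $\alpha,\beta\in\pi\Z$ at both ends. Since $\gamma$ is close to $\gamma_n$, Lemma \ref{Lcoord}(i) gives
\[
\Theta(0)=0,\qquad\Theta(S)=S_n\,\omega(\eps_n,0)-(0,0,0,\mathrm{Im}\,\delta).
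\]
On the other hand, \eqref{Eforced} and Step 2 give $\Theta(s)=s\,\omega(\eps,0)+O(\mathsf e)$ on $[0,S]$. Therefore
\begin{equation}\label{Etwist}
S\,\omega(\eps,0)+(0,0,0,\mathrm{Im}\,\delta)=S_n\,\omega(\eps_n,0)+O(\mathsf e).
\end{equation}
The ratios $\omega_3/\omega_i=\Phi_i/2\pi$, $i=1,2$, are local coordinates in the $\eps$-plane by Lemma \ref{Lexp}. So the left side of \eqref{Etwist}, divided by $S_n$, is a local diffeomorphism in the variables $(\eps,\delta/S_n)$. Hence $|\delta|+n|\eps-\eps_n|\leq C\mathsf e$. It follows that $\Theta(s)=s\,\omega(\eps_n,0)+O(\mathsf e)$, and so $|\gamma-\gamma_n|\leq C\mathsf e$ on $[0,S]$. By symmetry, $\sup|\bar\yy|\leq C\mathsf e$. With Step 1, this completes the proof.
\end{proof}

\begin{proposition}\label{Pdegree}
For a suitable $C_0$ and all large $n$, the system \emph{(a)--(d)} with $\kappa=1$ has a solution in $\mathcal O$.
\end{proposition}
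\begin{proof}
Write (a) as
\[
\yy=(\Delta_\delta-1)^{-1}\big(\Ncal_\delta(Y)-\Delta_\delta X_n-\yy+\kappa f+\psi_1K(X_n)\big).
\]
The expression in parentheses depends continuously on the unknowns and is bounded in $L^3$, and $W^{2,3}$ embeds compactly in $C^1$. Equations (b), (c) and (d) are finite-dimensional, of the same dimensions as $K$, $\delta$ and $(\zeta,\lambda)$. So the system is a compact perturbation of the identity.

Choose $C_0$ larger than the constant in Proposition \ref{Papriori}. By that proposition, Lemma \ref{Lmodel} and Lemma \ref{Lneck}(ii), there is no solution on $\partial\mathcal O$ for any $\kappa$. The Leray--Schauder degree is thus independent of $\kappa$.

For $\kappa=0$, equation (d) decouples from the others, and the only solution is $(0,0,0,\zeta_*,\lambda_*)$. We check that it is nondegenerate. For (d) this is Lemma \ref{Lmodel}. A solution of the linearization of (a)--(c) has $\xi=0$ and $K=0$ by Proposition \ref{Plin}. Its mean solves the linearization of \eqref{Eode}, with $\Theta(0)$ and $\hh$ fixed. It therefore satisfies the linearization of \eqref{Etwist} without error term, and so the variations of $\eps$ and $\delta$ vanish. Hence the degree is $\pm1$.
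\end{proof}

\subsection{The surface $\Sigma_n$}
Take a solution from Proposition \ref{Pdegree}. Remove from $\T_{n,\delta}$ the $2m$ open discs of radius $\varrho$ centered at $\pm w_0+2\pi il/m$. Glue the resulting boundary circles in pairs, using the conformal identifications
\[
w_0+\frac{2\pi il}m+z\ \sim\ -w_0+\frac{2\pi il}m-\jmath z .
\]
This gives a closed connected surface $\Sigma_n$ with a conformal structure, and $\chi(\Sigma_n)=-2m$. It is orientable exactly when $\jmath$ is holomorphic, so it is diffeomorphic to $M$.

Define $X\colon\Sigma_n\to\Sph^4$ by $X=\hat X+\pi l_*e_\phi$ on the neck at $w_0$, by $\Gamma$-equivariance on the other necks, and by $X=Y$ elsewhere. By Lemma \ref{Lneck}(i), these definitions agree.

\begin{proposition}\label{Pconf}
For large $n$, the map $X$ is harmonic and weakly conformal.
\end{proposition}
\begin{proof}
By (a) and Lemma \ref{Lneck}(iv), $X$ is smooth and its tension field is $\psi_1K(X_n)$. The energy is invariant under isometries of $\Sph^4$, so the tension field is $L^2$-orthogonal to $K(X)$. Since $X$ is close to $X_n$ on the support of $\psi_1$, this forces $K=0$. Thus $X$ is harmonic and $\Hcal$ is holomorphic.

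On the neck at $w_0$, we have $\Hcal=\sum q_lz^{l-2}$. Lemma \ref{Lneck}(i) gives $|q_{-l}|=\varrho^{2l}|q_l|$, and (d) gives $q_0=q_{\pm1}=0$. Let $\mu=\sup_{|z|=R}|\Hcal|$. By Cauchy's estimates, the principal part $\sum_{l\leq-2}q_lz^{l-2}$ is bounded by $C\mu\varrho^4|z|^{-4}$ for $|z|\geq R$. The same holds at the other centers, by symmetry.

Lift to $\C$ and sum the principal parts over all centers. The centers are $4R$-separated. So the sum converges, is doubly periodic, and is bounded by $C\mu\varrho^4$ outside the discs of radius $R$. The difference between $\Hcal$ and this sum extends to a doubly periodic entire function, which is constant. By (c), the constant is $O(\mu\varrho^4)$. Hence $\mu\leq C\mu\varrho^4$. For large $n$ this gives $\mu=0$, and so $\Hcal=0$.
\end{proof}

\section{Embeddedness}\label{Semb}

Since $\mathbf q=0$, Lemmas \ref{Lmodel} and \ref{Lneck}(ii) show that $(\zeta,\lambda)\to(\zeta_*,\lambda_*)$. So the necks, dilated by $1/\tau$, converge to $Z_*$. The convergence is smooth by elliptic regularity.

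\begin{proposition}\label{Pemb}
For large $n$, the map $X$ is an embedding.
\end{proposition}
\begin{proof}
Represent points of $\Sigma_n$ by points of $\T_n$ outside the removed discs. At distance at least $L\tau$ from the centers, Lemma \ref{Lneck}(iii) gives $|\nabla X-\nabla X_n|\leq C/L+o(1)$. Within distance $L\tau$, the rescaled map converges to $Z_*$. Taking $L$ large shows that $X$ is an immersion.

Suppose that, along a subsequence, two distinct points $w=s+it$ and $w'=s'+it'$ have the same image. Call a sequence of points \emph{far} if its distance from the centers is bounded below. After passing to a subsequence, each of $w,w'$ is far or has distance from the centers tending to zero. By \eqref{Eclose} and Lemma \ref{Lneck}(iii), $X-X_n$ is $O(\tau)=o(1/n)$ at far points, and $O(1/n)$ everywhere.

\emph{Step 1: both points lie in one neck.} Suppose both are far. Lemma \ref{Lsep} gives $s'-s\to0$, and the $\theta$-coordinate then gives $w'-w\to0$. Near such points $\nabla X-\nabla X_n\to0$, so $w=w'$, a contradiction. By symmetry, we may thus assume that $w=w_0+z$ with $\varrho\le|z|\to0$. By the definition of $F$ and \eqref{Egap},
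\begin{equation}\label{Edisp}
\nu\big(X(w)-X_n(w)\big)=-\frac{\mathsf c\,d_*+o(1)}n,\qquad\mathsf c=\frac{\log|z|}{\log\varrho}\in[0,1].
\end{equation}

The $(y,x)$-components of $\gamma_n(s)$ and $\gamma_n(s')$ differ by $O(1/n)$. By Lemma \ref{Lcross}, $s'=\pm s''+lT$ for some $l\in\Z$ and $s''\to s_*$. If the sign is $+$, then $s''-s=O(1/n)$. If the sign is $-$, then transversality gives
\begin{equation}\label{Enear}
|s-s_n|+|s''-s_n|=O(1/n).
\end{equation}
Suppose $n$ does not divide $l$, so that $w'$ is far. Compare $\nu(X(w))$ with $\nu(X(w'))$ modulo $2\pi$, using \eqref{Esym}, \eqref{Egap}, \eqref{Enu} and \eqref{Edisp}. According to the sign, we get
\[
\frac{2\pi lk}n\equiv-\frac{\mathsf c\,d_*+o(1)}n\qquad\text{or}\qquad\frac{2\pi lk}n\equiv\frac{(2-\mathsf c)d_*+o(1)}n .
\]
The left side is at distance at least $2\pi/n$ from $2\pi\Z$, while $2|d_*|<\pi$. This is a contradiction. So $n$ divides $l$, and the $\theta$-coordinate shows that $w'=\pm(w_0+z')$ with $\varrho\leq|z'|\to0$. According to the sign, $\hat X(z)=\hat X(z')$ or $\hat X(z)=\iota\hat X(z')$.

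\emph{Step 2: the neck is embedded.} If $|z|/\tau$ and $|z'|/\tau$ are both bounded, we contradict the $C^1$ convergence to the embedding $Z_*$. So assume, after exchanging the points, that $|z'|\geq|z|$ and $|z'|/\tau\to\infty$.

Suppose $\hat X(z)=\hat X(z')$. We have $\hat Y(z')-\hat Y(z)=\mathsf A(z'-z)+o(|z'-z|)$, so it suffices to show that $\mathsf S(z')-\mathsf S(z)=o(|z'-z|)$. If $|z|/\tau\to\infty$, this follows by integrating $|\nabla\mathsf S|\leq C\tau/|z|$ along a path of length at most $C|z'-z|$ outside the disc of radius $|z|$. If $|z|=O(\tau)$, the difference is $O(\tau\log(|z'|/\tau))=o(|z'|)$. In both cases $z=z'$, a contradiction.

Suppose $\hat X(z)=\iota\hat X(z')$. By \eqref{Enear}, $\mathrm{Re}\,z$ and $\mathrm{Re}\,z'$ are $O(1/n)$. So \eqref{Enu} and \eqref{Eclose} give $\nu(\hat Y(z)-\hat Y(0))=O(n^{-2}+\tau)=O(\tau)$. By \eqref{Eneck},
\[
\nu(\hat X(z))=\nu(F)\log(|z|/\varrho)+O(\tau),
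\]
and likewise for $z'$. Since $\nu\circ\iota=-\nu$, we obtain
\[
0=\nu(\hat X(z))+\nu(\hat X(z'))=\nu(F)\log\frac{|z||z'|}{\varrho^2}+O(\tau).
\]
But $\nu(F)/\tau\to d_*\neq0$ and the logarithm tends to infinity. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{Tmain} and \ref{Tprecise}]
By Propositions \ref{Pconf} and \ref{Pemb}, $X$ is a $\Gamma$-equivariant minimal embedding of $\Sigma_n\cong M$. Its image is within $O(|\eps|^{1/2})+o(1)$ of the Clifford torus, so it lies in $\mathcal U$ when $\eps$ is small and $n$ is large. Its conformal factor on the complement of the discs is bounded above, and is bounded below away from the necks. So its area is comparable to $n$. The convergence of the necks was noted at the start of this section. This proves Theorem \ref{Tprecise}.

The closed surfaces with $\chi=-2m$ are the orientable surface of genus $m+1$ and the nonorientable surface of genus $2m+2$. Together with Lemma \ref{Lsep}, which treats the torus, this proves Theorem \ref{Tmain}.
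\end{proof}

\appendix
\section{Expansions at the Clifford torus}\label{Sapp}

Here we prove Lemma \ref{Lexp}. Let $\hh=0$ and $\tilde u=u-\frac52$, and define a small $v_+>0$ by $v_+^2(5-v_+^2)=\eps_2$. Then
\begin{align*}
P(u)&=(\eps_1-\tilde u^2)\big(\tfrac{25}4-\eps_2-\tilde u^2\big),\\
P(v^2)&=(v_+^2-v^2)(5-v_+^2-v^2)\big(\tfrac{25}4-\eps_1-5v^2+v^4\big).
\end{align*}
Substituting $\tilde u=\sqrt{\eps_1}\cos\tilde\alpha$ and $v=v_+\sin\tilde\beta$ in \eqref{Esep} gives
\begin{align*}
\frac{d\sigma}{d\tilde\alpha}&=\frac{\sqrt{10}}{25}\Big(1-\frac{\tilde u}5+\frac{7\tilde u^2}{50}+\frac{2\eps_2}{25}+\cdots\Big),\\
\frac{d\sigma}{d\tilde\beta}&=\frac{2\sqrt5}{25}\Big(1+\frac{2\eps_1}{25}+\frac{v_+^2}{10}+\frac{v^2}2+\cdots\Big).
\end{align*}
These are analytic in $\sqrt{\eps_1}$ and $\eps_2$. Integrals over a period are even in $\sqrt{\eps_1}$, hence analytic in $\eps$ near $0$. In the rest of this appendix, $\approx$ denotes equality up to $O(|\eps|^2)$. We obtain
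\[
T_1\approx\frac{2\pi\sqrt{10}}{25}\Big(1+\frac{7\eps_1+8\eps_2}{100}\Big),\qquad T_2\approx\frac{4\pi\sqrt5}{25}\Big(1+\frac{8\eps_1+7\eps_2}{100}\Big).
\]
In particular $\rho\approx\sqrt2\,(1+\frac{\eps_1-\eps_2}{100})$, so $\partial\eps_2\to1$. To the same order, the $\sigma$-means of $\tilde u$, $\tilde u^2$ and $v^2$ are $-\eps_1/10$, $\eps_1/2$ and $\eps_2/10$.

Put $\tilde c=c-\frac52$. Then $-P(c)=(\tilde c^2-\eps_1)(c(5-c)-\eps_2)$. The means of $1/(u-c)$ and $1/(v^2-c)$ are, to the same order,
\[
-\frac1{\tilde c}\Big(1-\frac{\eps_1}{10\tilde c}+\frac{\eps_1}{2\tilde c^2}\Big)\qquad\text{and}\qquad-\frac1c\Big(1+\frac{\eps_2}{10c}\Big).
\]
Substituting in \eqref{Erate} gives
\[
\Omega_c\approx\frac52\sqrt{5-c}\,\Big(1+\frac{\eps_1}{10\tilde c}-\frac{\eps_2}{10(5-c)}-\frac{\eps_1+\eps_2}{25}\Big).
\]
Hence $\Omega=2\Omega_1+\Omega_4\approx\frac{25}2\big(1-\frac2{25}(\eps_1+\eps_2)\big)$, and
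\[
\Phi_1\approx\pi\sqrt{10}\Big(1-\frac{\eps_1}{100}\Big),\qquad\Phi_2\approx2\pi\sqrt5\Big(1-\frac{\eps_2}{100}\Big).
\]
This proves the assertions about $\Phi_1$ and $\Phi_2$. It also gives
\[
D(c)=\frac{\sqrt{5-c}}5\Big(\frac{10}{5-c}-\frac{10}{\tilde c}-7\Big).
\]
The stated values follow, using $\sqrt{5-c_\pm}=\frac{\sqrt6}2\mp1$.

Finally, $36J_2=18+O(|\eps|)$, while $1/B(u)=\frac49+\frac{16}{81}\tilde u^2+\cdots$ and $-1/B(v^2)=\frac14+\frac5{16}v^2+\cdots$. So the oscillating parts of $\dot\phi$ are, to leading order, $\frac{16}9\eps_1\cos2\alpha$ and $-\frac9{16}\eps_2\cos2\beta$. Integrating in $\sigma$ shows that $G_1/\eps_1$ and $G_2/\eps_2$ are analytic in $(\sqrt{\eps_1},\eps_2)$, with values $\frac{8\sqrt{10}}{225}\sin2\alpha$ and $-\frac{9\sqrt5}{400}\sin2\beta$ at the origin. The function $G_2/\eps_2$ is in fact analytic in $\eps$. The limits of $\partial G_1$ and $\partial G_2$ follow. \qed

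\end{document}
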